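\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{A\arabic{condition}}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sF}{\mathscr F}
\newcommand{\sR}{\mathscr R}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

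\begin{document}
\title[Local limit theorems on solvable Lie groups]{Local limit theorems for random walks on solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z_n=X_1\cdots X_n$ be a random walk on a simply connected solvable Lie group whose non-zero roots have their real parts in an open half-space. Suppose that the law of $X_1$ is adapted, non-lattice and centred, with moments of all orders. Neither a density nor symmetry is required, so that finitely supported laws are allowed. We prove that $n^{\kappa}\,\EE f(Z_n)$ converges, for every continuous compactly supported function $f$, to the integral of $f$ against a non-zero Radon measure, which we express through two stationary measures. The exponent $\kappa$ is determined by a Dirichlet eigenvalue of the cone of roots and by the growth degree of a nilpotent quotient. For such walks this solves the local limit problem on all non-nilpotent exponential Lie groups of Varopoulos' class NC. On exponential groups outside this class we show that the decay is faster than any power. Exact asymptotics for heat kernels and for walks with drift follow. The proofs rest on a conditioned integral limit theorem on the group and on a concentration bound obtained by exchanging consecutive increments.
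\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Introduction and assumptions}
Let $G$ be a connected and simply connected solvable Lie group, and let $(X_i)_{i\geq1}$ be independent random elements of $G$ with common law $\mu$. Put $Z_0=1$ and $Z_n=X_1\cdots X_n$. Given a target function $f\in C_c(G)$, we are interested in the expectation
\begin{equation}\label{object}
\EE f(Z_n)=\int_G f\,d\mu^{*n}.
\end{equation}
The local limit problem asks for a normalization under which the measures $\mu^{*n}$ converge to a non-zero Radon measure; see \cite{BreS} and the introduction of \cite{BBllt}. On $\RR^d$ it was solved by Stone \cite{Sto}. On nilpotent groups it was solved, without any regularity of $\mu$, through the work of Breuillard \cite{Bre}, Diaconis and Hough \cite{DH}, Hough \cite{Hou}, and B\'enard and Breuillard \cite{BBllt}.

Much less is known when $G$ has exponential growth. Varopoulos \cite{Var96,Var21} divided these groups into two classes, C and NC, and estimated the convolution powers of symmetric densities from above and below. The decay is stretched exponential in the first class and polynomial in the second, with an exponent governed by a cone. Limits have been obtained in special cases. Bougerol \cite{Bou} treated particular measures on groups arising from the Iwasawa decomposition. Le Page and Peign\'e treated absolutely continuous measures on $\RR^k\rtimes\RR_+^*$ in \cite{LP97}, and the direct product of this group with a vector space in \cite{LP99}. For some discrete walks on the affine group of the line, a quasi-local theorem is due to Konakov, Menozzi and Molchanov \cite{KMM}.

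Here we find the asymptotics of \eqref{object} for possibly singular laws on every exponential group of class NC, by means of the convolution method that Grama and Xiao \cite{GX} developed for walks on the half-line. We begin with the notation and the hypotheses.

Let $\fg$ be the Lie algebra of $G$, let $\pi:G\to G/[G,G]\simeq\RR^d$ be the projection and let $S_n=\pi(Z_n)$. We write $|g|$ for the distance from $g$ to $1$ in a left-invariant Riemannian metric. By Lie's theorem, the adjoint representation of $\fg$ on $\fg_\CC$ is triangular in some basis. Its diagonal entries vanish on $[\fg,\fg]$ and so define $\RR$-linear maps $\RR^d\to\CC$, called roots. Let $\sR$ be the set of non-zero roots. Throughout the paper $G$ is not nilpotent, which means that $\sR\neq\emptyset$.

\begin{condition}\label{A1}
The support of $\mu$ generates a dense subgroup of $G$, and the law of $S_1$ is not carried by a coset of a proper closed subgroup of $\RR^d$.
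\end{condition}

\begin{condition}\label{A2}
$\EE S_1=0$ and $\EE|X_1|^r<\infty$ for all $r>0$.
\end{condition}

\begin{condition}\label{A3}
The cone $\sC=\{s\in\RR^d:\re\alpha(s)<0\text{ for all }\alpha\in\sR\}$ is not empty.
\end{condition}

For the group of maps $x\mapsto ax+b$, the moments in \ref{A2} are those of $|\log a|$ and $\log(1+|b|)$. Recall that $G$ is called exponential if $\exp:\fg\to G$ is a diffeomorphism; every connected Lie group of real triangular matrices is of this kind. In an exponential group each $\alpha\in\sR$ has a non-zero real part, and \ref{A3} is exactly the condition NC.

Fix a Cartan subalgebra $\fq$ of $\fg$, with corresponding connected subgroup $Q$ and root space decomposition $\fg_\CC=\fq_\CC\oplus\bigoplus_{\alpha\in\sR}\fg_\alpha$. Under \ref{A3} a sum of elements of $\sR$ is never zero. Hence $\fn=\fg\cap\bigoplus_{\alpha\in\sR}\fg_\alpha$ is a nilpotent ideal, and
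\[
G=N\rtimes Q,
\]
where $N=\exp\fn$ and $Q$ are simply connected and nilpotent. The group $G$ acts on $G/Q\simeq N$ by $(bq)\cdot u=bquq^{-1}$, for $b,u\in N$ and $q\in Q$.

Under \ref{A1} and \ref{A2} we choose coordinates on $\RR^d$ in which $S_1$ has identity covariance. If $d=1$, set $p=1$. If $d\geq2$, let $\lambda_1$ be the first Dirichlet eigenvalue of the spherical domain $\sC\cap\mathbb S^{d-1}$ and set
\[
p=\sqrt{\lambda_1+(d/2-1)^2}-(d/2-1).
\]
As $\sC$ lies in a half-space, $p\geq1$. With $\fq^1=\fq$ and $\fq^{i+1}=[\fq,\fq^i]$, define
\begin{equation}\label{kappa}
d_Q=\sum_{i\geq1}\dim\fq^i,\qquad \kappa=p+\frac{d_Q}{2}.
\end{equation}
The law $\mu^*$ of $X_1^{-1}$ also satisfies \ref{A1} and \ref{A2}, with the same $p$ and $\kappa$. All objects attached to this dual law carry a star.

\subsection{The walk on the homogeneous space}
Our first result produces the measures out of which the limit of \eqref{object} is built.

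\begin{theorem}\label{ThmHom}
Assume \ref{A1}, \ref{A2} and \ref{A3}. Then there is a non-zero Radon measure $\nu$ on $N$ such that, for any $u\in N$ and $\varphi\in C_c(N)$,
\[
\lim_{n\to\infty}n^{p/2}\,\EE\varphi(Z_n\cdot u)=\int_N\varphi\,d\nu .
\]
Moreover, $\nu$ is stationary: $\mu*\nu=\nu$.
\end{theorem}

For the affine group, stationary Radon measures of centred walks were constructed by Babillot, Bougerol and \'Elie \cite{BBE}.

\subsection{The walk on the group}
The next statement is the main result of the paper. We shall deduce it from Theorems \ref{ThmLoc} and \ref{ThmCLLT}. Let $dz$ be a Haar measure on $Q$.

\begin{theorem}\label{ThmMain}
Assume \ref{A1}, \ref{A2} and \ref{A3}. Then, for any $f\in C_c(G)$,
\begin{equation}\label{main}
\lim_{n\to\infty}n^{\kappa}\,\EE f(Z_n)
=c_\mu\int_N\int_N\int_Q f(uzv^{-1})\,dz\,\nu(du)\,\nu^*(dv),
\end{equation}
where $c_\mu\in(0,\infty)$ is given by \eqref{cmu}. The right hand side defines a non-zero Radon measure $\mu_\infty$ on $G$, and $\mu*\mu_\infty=\mu_\infty*\mu=\mu_\infty$. If $\supp\mu$ generates a dense subsemigroup, then $\mu_\infty$ has full support.
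\end{theorem}

Theorem \ref{ThmMain} goes beyond \cite{Bou,LP97,LP99} in two respects. The group is arbitrary subject to \ref{A3}: there may be any number of roots, and both $N$ and $Q$ may be non-commutative. Also, $\mu$ may be singular. As far as we know, the latter point is new already for the group $ax+b$, where $\kappa=3/2$; the uniform law on the three maps $x\mapsto 2x$, $x\mapsto3x+1$, $x\mapsto x/6$ is an example.

In higher rank the exponent depends on $\mu$. For upper triangular $3\times3$ matrices with positive diagonal and determinant one,
\[
\kappa=1+\frac{\pi}{\arccos(-\gamma)},
\]
where $\gamma$ is the correlation of the two simple roots evaluated at $S_1$. For the semi-direct product of $\RR$ with the Heisenberg group acting through a non-trivial character, $p=1$, $d_Q=4$ and $\kappa=3$.

Among exponential groups, condition \ref{A3} is necessary for a polynomial rate.

\begin{theorem}\label{ThmC}
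Assume \ref{A1} and \ref{A2}. Suppose that $\re\alpha\neq0$ for every $\alpha\in\sR$ and that \ref{A3} fails. Then $\PP(Z_n\in K)=O(n^{-r})$ for any compact set $K\subset G$ and any $r>0$. If $\mu$ has compact support, then $\PP(Z_n\in K)=O(e^{-cn^{1/3}})$ for some $c>0$.
\end{theorem}

For symmetric densities the last bound is due to Varopoulos \cite{Var96}. We do not obtain exact asymptotics in this regime, and we do not treat groups with a non-zero purely imaginary root.

\subsection{Densities and heat kernels}
For regular laws Theorem \ref{ThmMain} gives pointwise limits. Densities are taken with respect to a left Haar measure.

\begin{corollary}\label{CorHeat}
Assume \ref{A3}.

\noindent 1. Let $\mu$ satisfy \ref{A1} and \ref{A2} and have a density in $C_c(G)$. Let $\varphi_n$ be the continuous density of $\mu^{*n}$. Then $n^\kappa\varphi_n$ converges locally uniformly to a density of $\mu_\infty$, which is everywhere positive if $\mu$ is symmetric.

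\noindent 2. Let $(\varphi_t)_{t>0}$ be the heat kernel of a sum of squares of left-invariant vector fields which generate $\fg$, and let $\kappa$ be the exponent of the law with density $\varphi_1$. Then, as $t\to\infty$, $t^\kappa\varphi_t$ converges locally uniformly to a positive function.
\end{corollary}

Thus, on these groups, the two-sided polynomial estimates of Varopoulos become asymptotic equivalences.

\subsection{Random walks with drift}
Since \eqref{main} holds with a target function, a drift can be removed by a change of measure.

\begin{condition}\label{A4}
There is a linear form $\vartheta$ on $\RR^d$ such that $\EE(1+|X_1|)^re^{\vartheta(S_1)}<\infty$ for all $r>0$ and $\EE S_1e^{\vartheta(S_1)}=0$.
\end{condition}

This holds if $\mu$ has compact support and $0$ is interior to the convex hull of $\pi(\supp\mu)$. Put $\varrho=\EE e^{\vartheta(S_1)}$. Denote by $\kappa_\vartheta$ and $\mu_{\vartheta,\infty}$ the exponent and the limit measure of the law $\mu_\vartheta=\varrho^{-1}e^{\vartheta\circ\pi}\mu$.

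\begin{theorem}\label{ThmDrift}
Assume \ref{A1}, \ref{A3} and \ref{A4}. Then, for any $f\in C_c(G)$,
\[
\lim_{n\to\infty}\varrho^{-n}n^{\kappa_\vartheta}\,\EE f(Z_n)=\int_G fe^{-\vartheta\circ\pi}\,d\mu_{\vartheta,\infty}.
\]
\end{theorem}

\subsection{Method of the proof}\label{SecMethod}
Write $X_j=b_jq_j$ with $b_j\in N$ and $q_j\in Q$. Then
\begin{equation}\label{BY}
Z_n=B_nY_n,\qquad Y_n=q_1\cdots q_n,\qquad B_n=\prod_{j=1}^n Y_{j-1}b_jY_{j-1}^{-1},
\end{equation}
the factors being ordered from left to right. For a given $n$ we realize the dual walk by $X_j^*=X_{n+1-j}^{-1}$, $1\leq j\leq n$. From $Z_n=Z_{n-k}(Z_k^*)^{-1}$ we get
\begin{equation}\label{dual}
Z_n=B_{n-k}\,Y_n\,(B_k^*)^{-1},\qquad 0\leq k\leq n.
\end{equation}
While $S_j$ is deep inside $\sC$, the factors in \eqref{BY} are very close to $1$. This link between $G$ and a walk killed outside a cone underlies \cite{Var96} and, in rank one, \cite{LP97}.

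The idea that we take from \cite{GX}, which refines \cite{DW15}, is the following. One isolates a block of about $\delta n$ steps, ignores the killing there, and applies the ordinary local limit theorem to it. The rest of the path needs only a conditioned integral limit theorem. The outcome is a convolution with a kernel of variance $\delta$, which disappears as $\delta\to0$. We put the short block in the middle, taking $k\approx(1-\delta)n/2$. On paths whose first and last $k$ steps stay in a translate of $\sC$, \eqref{dual} becomes $Z_n\approx B_kY_n(B_k^*)^{-1}$. The two long blocks produce $\nu$ and $\nu^*$. The short block acts only through the nilpotent group $Q$, where \cite{BBllt} applies, and produces $dz$. No smoothing in the direction of $N$ is needed, nor any formula for the killed limit diffusion.

In contrast with \cite{GX}, there is no killing in \eqref{object}, so we must show that the other paths contribute little. For an atomic law the path $(S_j)$ may determine $B_n$ completely, and conditioning on it leaves no randomness. Instead we exchange consecutive increments at the first passage times of $S_j$ above a sequence of levels. This adds a lacunary sum with random signs to a coordinate of $B_n$. Exchanges of increments were used for a different purpose, Fourier decay on nilpotent groups, by Diaconis and Hough \cite{DH}.

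\section{Limit theorems on the nilpotent quotient}

In what follows $c$ stands for positive constants which may depend on $G$, on $\mu$ and on the compact sets, points and target functions under consideration. Further dependence is shown by indices. We write $\EE(\xi;\Gamma)$ for the integral of $\xi$ over the event $\Gamma$, and $\sF_n=\sigma(X_1,\dots,X_n)$.

\subsection{Preliminary results}
The first lemma is a standard piece of structure theory. It does not use \ref{A3}.

\begin{lemma}\label{LemAff}
There is a set $\sR_0\subset\sR$ with the following properties.

\noindent 1. Each element of $\sR$ is a sum of elements of $\sR_0$, repetitions being allowed.

\noindent 2. For each $\alpha\in\sR_0$, the group $G$ acts continuously on $\CC$ by maps
\[
g(w)=e^{\alpha(\pi(g))}w+\beta(g)
\]
which do not all commute, and $\beta$ vanishes on $Q$.
\end{lemma}

\begin{proof}
Let $\fr$ be the subalgebra of $\fg_\CC$ generated by the spaces $\fg_\alpha$, $\alpha\in\sR$. It is normalized by $\fq$, and it is nilpotent since it lies in $[\fg_\CC,\fg_\CC]$. Let $\sR_0$ be the set of weights of $\fq$ in $\fr/[\fr,\fr]$. This quotient is spanned by the images of the $\fg_\alpha$, so $\sR_0\subset\sR$. The successive quotients of the lower central series of $\fr$ are quotients of tensor powers of $\fr/[\fr,\fr]$, which proves part 1.

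Let $\alpha\in\sR_0$. By Lie's theorem there is a non-zero linear form $\beta'$ on $\fr$, vanishing on $[\fr,\fr]$, such that $\beta'([x,y])=\alpha(x)\beta'(y)$ for $x\in\fq$ and $y\in\fr$. It vanishes on the zero weight space $\fr\cap\fq_\CC$, so it extends to $\fg_\CC=\fq_\CC+\fr$ by zero on $\fq_\CC$. The identity
\[
\beta'([x,y])=\alpha(x)\beta'(y)-\alpha(y)\beta'(x)
\]
holds when each of $x,y$ belongs to $\fq_\CC$ or to $\fr$, hence for all $x,y$, and its two sides are not identically zero. Therefore $x\mapsto\left(\begin{smallmatrix}\alpha(x)&\beta'(x)\\0&0\end{smallmatrix}\right)$ is a representation of $\fg$ with non-commutative image. It integrates to the required action because $G$ is simply connected.
\end{proof}

For the rest of this section we assume \ref{A1}, \ref{A2} and \ref{A3}. Fix $s_0\in\sC$ with $\re\alpha(s_0)\leq-1$ for all $\alpha\in\sR$, and define
\[
h(s)=\max_{\alpha\in\sR_0}\frac{\re\alpha(s)}{|\re\alpha(s_0)|},\qquad H_n=\max_{0\leq j\leq n}h(S_j).
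\]
The function $h$ is subadditive and positively homogeneous, $\sC=\{h<0\}$, and $h(s+Ms_0)=h(s)-M$. If $h(s)\geq M>0$, then $\re\alpha(s)\geq M$ for some $\alpha\in\sR_0$. If $h(s)\leq0$, then $\re\alpha(s)\leq h(s)$ for all $\alpha\in\sR$, by Lemma \ref{LemAff}.

We choose the metric on $G$ so that $\fn\perp\fq$. Then $|q|\leq|bq|$ for $b\in N$ and $q\in Q$, and $|q|$ is also the intrinsic distance from $q$ to $1$ in $Q$. The intrinsic distance from $b$ to $1$ in $N$ is denoted by $|b|_N$.

\begin{lemma}\label{LemContr}
Let $g=bq$ with $b\in N$, $q\in Q$, and let $y\in Q$ satisfy $h(\pi(y))\leq0$. Then
\[
|yby^{-1}|_N\leq c\,(1+|y|)^c\exp\big(h(\pi(y))+c|g|\big).
\]
\end{lemma}

\begin{proof}
For any $y\in Q$, conjugation by $y$ is Lipschitz on $N$ with constant $\|\Ad(y)|_\fn\|$. Write $g$ as a product of at most $|g|+1$ elements of the unit ball and apply \eqref{BY}. This gives $|b|_N\leq ce^{c|g|}$. On $\fg_\alpha$, the representation $\Ad$ of $Q$ is $e^{\alpha\circ\pi}$ times a unipotent representation, and the latter grows polynomially. Hence $\|\Ad(y)|_\fn\|\leq c(1+|y|)^ce^{h(\pi(y))}$ when $h(\pi(y))\leq0$.
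\end{proof}

\subsection{The unconditioned local limit theorem}
We identify $Q$ with $\fq$ through the exponential map, so that Haar measure is Lebesgue measure and $y^{-1}=-y$. Choose subspaces $\fm_i$ with $\fq^i=\fm_i\oplus\fq^{i+1}$. As $\fn\subset[\fg,\fg]$, the map $\pi$ identifies $\fm_1$ with $\RR^d$. Let $y^{(i)}$ be the component of $y$ in $\fm_i$ and let $D_ty=\sum_it^iy^{(i)}$. By \cite{Gui}, $1+|y|$ is comparable with $1+\max_i\|y^{(i)}\|^{1/i}$, and the ball of radius $R\geq1$ has volume of order $R^{d_Q}$. The locally uniform limit
\begin{equation}\label{graded}
y\circ y'=\lim_{t\to\infty}D_{1/t}\big((D_ty)(D_ty')\big)
\end{equation}
is the graded group law on $\fq$. It has the same inverse and the same Haar measure, each $D_t$ is an automorphism of it, and its Lie algebra is generated by $\fm_1$.

We use the centred case of the central and local limit theorems of B\'enard and Breuillard, \cite[Theorem 1.1]{BBclt} and \cite[Theorem 1.1]{BBllt}.

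\begin{theorem}[\cite{BBclt,BBllt}]\label{ThmBB}
There are an orthonormal basis $U_1,\dots,U_d$ of $\fm_1\simeq\RR^d$ and $U_0\in\fm_2$ with the following properties. Let $(W_t)$ be the left-invariant diffusion on $(\fq,\circ)$, started at $0$, with generator $\frac12\sum_{i=1}^dU_i^2+U_0$. Then $D_{1/\sqrt n}Y_n$ converges in law to $W_1$, which has a Schwartz density $\rho$. Moreover, there is $\ee_0>0$ such that, for any $F\in C_c(Q)$, as $n\to\infty$,
\begin{equation}\label{BBllt}
n^{d_Q/2}\,\EE F(yY_ny')-\int_QF(z)\,\rho\big(D_{1/\sqrt n}(y^{-1}zy'^{-1})\big)\,dz\longrightarrow0,
\end{equation}
uniformly in $y,y'\in Q$ with $|y|\leq n^{1/2+\ee_0}$.
\end{theorem}

By homogeneity, $W_t$ has density $\rho_t(y)=t^{-d_Q/2}\rho(D_{1/\sqrt t}y)$. The process $\pi(W_t)$ is a standard Brownian motion. We shall also need the following known moment bound.

\begin{lemma}\label{LemMom}
For any $r>0$ and $n\geq1$, $\EE|Y_n|^r\leq c_rn^{r/2}$.
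\end{lemma}

\begin{proof}
Give degree $i$ to the coordinates on $\fm_i$. If $P$ is a polynomial of degree at most $a$, then $P(yq)$ has degree at most $a$ in $(y,q)$. Every monomial of $P(yq)-P(y)$ involves $q$, and the coordinates of $q_1$ of degree one have mean zero. So the operator $TP(y)=\EE P(yq_1)-P(y)$ lowers the degree by at least two, and
\[
\EE P(Y_n)=\sum_{j\leq a/2}\binom njT^jP(0)=O(n^{a/2}).
\]
It remains to apply this to even powers of the coordinates.
\end{proof}

The next lemma says that any block of macroscopic length on which nothing is imposed yields the factor $n^{-d_Q/2}$. We call such a block free.

\begin{lemma}\label{LemFree}
Let $\delta,r>0$ and let $n$ be large enough in terms of $\delta$. Let $I\subset\{1,\dots,n\}$ be an interval with $m\geq\delta n$ elements, and let $\Gamma$ be an event determined by $(X_j)_{j\notin I}$. Then, for any $R\geq1$,
\[
\PP(\Gamma,\ |Y_n|\leq R)\leq cR^{d_Q}m^{-d_Q/2}\,\PP(\Gamma)+c_rn^{-r}.
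\]
\end{lemma}

\begin{proof}
Write $Y_n=yY'y'$, where $Y'$ is the product of the $q_j$ over $I$. By Lemma \ref{LemMom}, outside an event of probability at most $c_rn^{-r}$ we have $|y|\leq n^{1/2+\ee_0/2}\leq m^{1/2+\ee_0}$. The ball of radius $R$ is symmetric, so it is covered by $cR^{d_Q}$ right translates of the unit ball. Condition on $(X_j)_{j\notin I}$ and, for each translate, apply \eqref{BBllt} with one fixed $F$ dominating the indicator of the unit ball.
\end{proof}

\subsection{Conditioned integral limit theorems}
For $x\in\sC$, let $\tau_x=\inf\{j\geq1:x+S_j\notin\sC\}$. Note that $\{H_n<M\}=\{\tau_{Ms_0}>n\}$ for $M>0$. Since $\sC$ is convex, the results of Denisov and Wachtel \cite[Theorems 1 and 3]{DW15}, in the form given in \cite{DW19}, apply.

\begin{theorem}[\cite{DW15,DW19}]\label{ThmDW}
For any $x\in\sC$, the finite limit
\[
V(x)=\lim_{n\to\infty}n^{p/2}\,\PP(\tau_x>n)
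\]
exists, and there is $M_0\geq2$ such that $V(Ms_0)>0$ for $M\geq M_0$. If $V(x)>0$, the law of $S_n/\sqrt n$ given $\tau_x>n$ converges weakly to a probability $\omega_0$ on $\sC$, which has a positive density and does not depend on $x$.
\end{theorem}

We have to lift this theorem from $\RR^d$ to $G$. The following three statements are proved in Section \ref{SecApp}.

\begin{lemma}\label{LemCone}
For any $M\geq1$, $r>p$, $1\leq t\leq n$ and $\Gamma\in\sF_t$,
\begin{align}
\PP(H_n<M)&\leq cM^pn^{-p/2},\label{cone1}\\
\EE(|Y_n|^r;H_n<M)&\leq c_rM^pn^{(r-p)/2},\label{cone2}\\
\PP(\Gamma,\,H_n<M)&\leq cM^{2p}n^{-p/2}\big(t^{p/2}\,\PP(\Gamma,\,H_t<M)\big)^{1/2}.\label{cone3}
\end{align}
\end{lemma}

\begin{lemma}\label{LemRep}
For any $2\leq\ell\leq n$ there is an event $\Lambda_{\ell,n}\in\sF_n$ such that, for all $M\geq1$,
\[
\PP(\Lambda_{\ell,n},\,H_n<M)\leq cM^{3p+1}\ell^{-1/8}n^{-p/2}.
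\]
Outside $\Lambda_{\ell,n}$ we have $h(S_j)<0$ for $\ell\leq j\leq n$, and $|B_\ell^{-1}(Z_n\cdot u)|_N\leq c_u/\ell$ for each $u\in N$.
\end{lemma}

\begin{theorem}\label{ThmCILT}
There is a bounded probability density $\omega$ on $\fq$, positive almost everywhere on $\sD=\{y\in\fq:\pi(y)\in\sC\}$ and zero outside $\sD$, and there is a non-decreasing family $(\nu_M)_{M\geq M_0}$ of finite non-zero measures on $N$, with the following property. For any $M\geq M_0$, $u\in N$ and any bounded continuous $\Psi:N\times\fq\to\RR$,
\[
\lim_{n\to\infty}n^{p/2}\,\EE\big(\Psi(Z_n\cdot u,D_{1/\sqrt n}Y_n);H_n<M\big)=\iint\Psi(b,y)\,\nu_M(db)\,\omega(y)\,dy.
\]
\end{theorem}

In particular, as $Z_n\cdot1=B_n$, the conditioned variable $B_n$ converges in law without any rescaling.

\section{Concentration bounds outside the cone}

In this section we show that paths which go far outside the cone are negligible, and we deduce Theorems \ref{ThmHom} and \ref{ThmC}.

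\subsection{Formulation of the result}

\begin{theorem}\label{ThmLoc}
Assume \ref{A1}, \ref{A2} and \ref{A3}. Let $K\subset G$ be compact, $u\in N$ and $n'=\lfloor n/2\rfloor$. Then, for any $M\geq2$,
\begin{align}
\limsup_{n\to\infty}n^{\kappa}\,\PP\big(Z_n\in K,\ \max(H_{n'},H^*_{n'})\geq M\big)&\leq c/M,\label{loc1}\\
\limsup_{n\to\infty}n^{p/2}\,\PP\big(Z_nu\in KQ,\ H_n\geq M\big)&\leq c/M.\label{loc2}
\end{align}
\end{theorem}

\subsection{Auxiliary statements}
The following lemma takes the place of a density assumption.

\begin{lemma}\label{LemSwap}
Assume \ref{A1} and \ref{A2}. Let $\alpha\in\sR_0$ be such that $\lambda=\re\alpha\neq0$, and consider the action of Lemma \ref{LemAff}. For any $R>0$ there are $\theta,L_0>0$ such that, for all $L\geq L_0$, $M\geq8L$, $\ell\geq1$ and $w\in\CC$,
\[
\PP\Big(|Z_\ell(w)|\leq R,\ \max_{j\leq\ell}\lambda(S_j)\geq M\Big)\leq e^{-\theta M/L}+\ell\,\PP(|\lambda(S_1)|>L).
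\]
\end{lemma}

\begin{proof}
Let $\chi(g,g')=\beta(gg')-\beta(g'g)$. If $\chi(X_1,X_2)$ vanished almost surely, the elements of $\supp\mu$ would act by commuting maps. By \ref{A1} so would all elements of $G$, which is false. Hence there is $\eta\in(0,1)$ such that
\[
\theta_0:=\PP\big(\eta\leq|\chi(X_1,X_2)|\leq\eta^{-1}\big)>0.
\]
Put $J=\lfloor M/(4L)\rfloor-1$, so that $J\geq M/(12L)$. Let $\sigma_0=0$, and let $\sigma_i$ be the first even time $j>\sigma_{i-1}$ with $\lambda(S_j)\geq4iL$. These times are almost surely finite, as $\lambda(S_j)$ is a centred non-degenerate walk. Call $i\in\{1,\dots,J\}$ good if
\[
\eta\leq|\chi(X_{\sigma_i+1},X_{\sigma_i+2})|\leq\eta^{-1}.
\]
Since $\sigma_{i+1}\geq\sigma_i+2$, the strong Markov property shows that the number $\xi$ of good indices is binomial with parameters $J$ and $\theta_0$.

Let $\Gamma$ be the event that $|\lambda(\pi(X_j))|\leq L$ for all $j\leq\ell$ and that $\sigma_J\leq\ell-2$. Under the first of these requirements, the walk observed at even times up to $\ell$ moves by at most $2L$, so it passes the levels $4iL$ one at a time. If moreover $\lambda(S_j)\geq M$ for some $j\leq\ell$, then at the even time among $j-2$ and $j-3$ its value is at least $M-3L\geq4JL$, so $\Gamma$ occurs. It is therefore enough to bound $\PP(\Gamma,\,|Z_\ell(w)|\leq R)$. On $\Gamma$,
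\begin{equation}\label{levels}
4iL\leq\lambda(S_{\sigma_i})\leq4iL+2L,\qquad1\leq i\leq J.
\end{equation}

For even $j\leq\ell-2$, consider the exchange of $X_{j+1}$ and $X_{j+2}$. These exchanges generate a finite commutative group which preserves the law of the increments. It leaves invariant the values of $S$ at even times and the event $\Gamma$, and on $\Gamma$ it leaves invariant the times $\sigma_1,\dots,\sigma_J$ and the set of good indices. We have
\[
Z_\ell(w)=\sum_{j\leq\ell-2,\ j\text{ even}}e^{\alpha(S_j)}\beta(X_{j+1}X_{j+2})+\zeta,
\]
where $\zeta$ is invariant. The exchange at $j$ alters only the term with index $j$, from which it subtracts $e^{\alpha(S_j)}\chi(X_{j+1},X_{j+2})$.

Fix a point of $\Gamma$, and fix the order in all pairs except those following the good times $\sigma_i$. Take two of the remaining $2^\xi$ configurations, and let $i$ be the largest index at which they differ. By \eqref{levels}, the two values of $Z_\ell(w)$ are at distance at least
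\[
\eta e^{4iL}-\eta^{-1}\sum_{1\leq i'<i}e^{4i'L+2L}\geq e^{4iL}\big(\eta-2\eta^{-1}e^{-2L}\big)>2R,
\]
provided that $L_0$ is large. So at most one of these configurations satisfies $|Z_\ell(w)|\leq R$. Averaging over the group of exchanges gives
\[
\PP(\Gamma,\,|Z_\ell(w)|\leq R)\leq\EE\,2^{-\xi}=(1-\theta_0/2)^J\leq e^{-\theta_0M/(24L)}.\qedhere
\]
\end{proof}

Assume now \ref{A3} as well. Since $Q$ fixes $0\in\CC$, the relation $Z_\ell g\in KQ$ forces $Z_\ell(g(0))$ to lie in a bounded set. We apply Lemma \ref{LemSwap} to each $\alpha\in\sR_0$, with $L=\sqrt M$ and $M$ large. By \ref{A2}, we obtain for any $r>0$, $M\geq1$ and $\ell\geq1$,
\begin{equation}\label{anti}
\sup_{g\in G}\PP(Z_\ell g\in KQ,\ H_\ell\geq M)\leq c_r\,\ell\,M^{-r}.
\end{equation}

\subsection{Proof of Theorem \ref{ThmLoc}}
We start with \eqref{loc1}. Put $a=8(4p+2)$, $M_n=(n/8)^{1/a}$ and $n''=\lfloor n/4\rfloor$. Since $Z_n^*=Z_n^{-1}$, the bound \eqref{anti} with $\ell=n$, applied to both walks, gives for every $r$
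\[
\PP\big(Z_n\in K,\ \max(H_{n'},H^*_{n'})\geq M_n\big)=O(n^{-r}).
\]
We split the remaining values of the maximum into $O(\log n)$ dyadic intervals. The two walks play symmetric roles, up to replacing $K$ by $K^{-1}$. Thus it suffices to prove that, for large $n$ and all $M\in[2,M_n]$, the event
\[
A=\{Z_n\in K,\ M\leq H_{n'}<2M,\ H^*_{n'}<2M\}
\]
satisfies
\begin{equation}\label{dyadic}
\PP(A)\leq cM^{-1}n^{-\kappa}+c_rn^{-r}.
\end{equation}
Let $\ell=\lceil M^a\rceil$, so that $\ell\leq n''$. Write $\PP(A)=J_1+J_2$, where
\[
J_1=\PP(A,\,H_\ell<M),\qquad J_2=\PP(A,\,H_\ell\geq M).
\]

\textit{Bound of $J_1$.} On this event $h(S_j)\geq M$ for some $j\in(\ell,n']$, so $\Lambda_{\ell,n'}$ occurs. Use Lemma \ref{LemFree} with the free block $(n',n-n'']$, and then Lemma \ref{LemRep} and \eqref{cone1}:
\begin{align*}
J_1&\leq cn^{-d_Q/2}\,\PP(\Lambda_{\ell,n'},\,H_{n'}<2M)\,\PP(H^*_{n''}<2M)+c_rn^{-r}\\
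&\leq cM^{4p+1}\ell^{-1/8}n^{-\kappa}+c_rn^{-r}\leq cM^{-1}n^{-\kappa}+c_rn^{-r}.
\end{align*}

\textit{Bound of $J_2$.} For $R\geq1$ introduce the event
\[
\Xi(R)=\Big\{|Y_\ell^{-1}Y_n|\leq R,\ \max_{0\leq j\leq n''}h(S_{\ell+j}-S_\ell)<R,\ H^*_{n''}<R\Big\},
\]
which depends only on $X_{\ell+1},\dots,X_n$. Apply Lemma \ref{LemFree} to these $n-\ell$ increments, with the free block $(\ell+n'',n-n'']$. Together with \eqref{cone1} it gives
\[
\PP(\Xi(R))\leq cR^{d_Q+2p}n^{-d_Q/2-p}=cR^{2\kappa}n^{-\kappa}.
\]
Since $\ell+n''\leq n'$ and $h$ is subadditive, on $A$ the event $\Xi(c(M+|Y_\ell|))$ occurs. Recall that $M\leq\ell$. On $\{|Y_\ell|\leq\ell\}$ we condition on $X_{\ell+1},\dots,X_n$ and use \eqref{anti}. On $\{|Y_\ell|>\ell\}$ we condition on $\sF_\ell$ and use Lemma \ref{LemMom}. This yields
\begin{align*}
J_2&\leq c_r\ell M^{-r}\,\PP(\Xi(c\ell))+cn^{-\kappa}\,\EE\big(|Y_\ell|^{2\kappa};|Y_\ell|>\ell\big)\\
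&\leq\big(c_r\ell^{2\kappa+1}M^{-r}+c\ell^{-1}\big)n^{-\kappa}.
\end{align*}
Taking $r=a(2\kappa+1)+1$ here, we obtain \eqref{dyadic} and hence \eqref{loc1}.

For \eqref{loc2}, values $H_n\geq M_n$ are again excluded by \eqref{anti}. For $M\in[2,M_n]$ take $A=\{Z_nu\in KQ,\ M\leq H_n<2M\}$ and split it as above. Now
\[
J_1\leq\PP(\Lambda_{\ell,n},\,H_n<2M)\leq cM^{-1}n^{-p/2}.
\]
In the definition of $\Xi(R)$ keep only the second requirement, so that $\PP(\Xi(R))\leq cR^pn^{-p/2}$. The same two conditionings give $J_2\leq cM^{-1}n^{-p/2}$. Summing over dyadic intervals completes the proof.\qed

\subsection{Proof of Theorems \ref{ThmHom} and \ref{ThmC}}

\begin{proof}[Proof of Theorem \ref{ThmHom}]
Let $\nu$ be the increasing limit of $\nu_M$ as $M\to\infty$; it is not zero. Let $\varphi\in C_c(N)$ be non-negative with support $K$. The relation $Z_n\cdot u\in K$ means that $Z_nu\in KQ$. By Theorem \ref{ThmCILT} and \eqref{loc2},
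\[
\limsup_{n\to\infty}\big|n^{p/2}\,\EE\varphi(Z_n\cdot u)-\nu_M(\varphi)\big|\leq c/M,\qquad M\geq M_0.
\]
Hence $\nu(\varphi)$ is finite and is the required limit.

To prove stationarity, put $\varphi_R(u)=\EE(\varphi(X_1\cdot u);|X_1|\leq R)$. This function belongs to $C_c(N)$, so $n^{p/2}\,\EE(\varphi(B_n);|X_1|\leq R)$ tends to $\nu(\varphi_R)$. From \eqref{loc2} and \eqref{cone3} with $t=1$,
\[
0\leq\nu(\varphi)-\nu(\varphi_R)\leq c/M+cM^{2p}\,\PP(|X_1|>R)^{1/2}.
\]
Let $R\to\infty$ and then $M\to\infty$. By monotone convergence, $(\mu*\nu)(\varphi)=\nu(\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By Lemma \ref{LemAff}, no $s$ satisfies $\re\alpha(s)<0$ for all $\alpha\in\sR_0$. So some convex combination of the forms $\re\alpha$, $\alpha\in\sR_0$, is zero. Let $\lambda$ be one of them with a positive coefficient. If $\re\alpha(S_j)<M$ for all $\alpha\in\sR_0$ and $j\leq n$, then $|\lambda(S_j)|\leq cM$ for all $j\leq n$. By the central limit theorem on consecutive blocks of length $\lceil M^2\rceil$, this has probability $O(e^{-cn/M^2})$ for large $M$. On the complementary event we use Lemma \ref{LemSwap} with $w=0$ and $\ell=n$. For $L\geq L_0$ and $M\geq8L$ we get
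\[
\PP(Z_n\in K)=O\Big(e^{-cn/M^2}+e^{-cM/L}+n\,\PP(|X_1|>cL)\Big).
\]
Take $M=n^{1/3}$. Choose $L=n^{1/6}$ in general, and let $L$ be a large constant when $\mu$ has compact support.
\end{proof}

\section{Conditioned local limit theorem on the group}

This section contains the convolution argument and the proofs of the remaining results.

\subsection{Formulation of the result}
With the densities of Theorem \ref{ThmCILT} for $\mu$ and $\mu^*$, set
\begin{equation}\label{cmu}
c_\mu=2^{\kappa}\int_\fq\omega(y)\,\omega^*(y)\,dy.
\end{equation}
Both densities are bounded and almost everywhere positive on $\sD$, so $0<c_\mu<\infty$. For $f\in C_c(G)$ put
\[
F(u,v)=\int_Qf(uzv^{-1})\,dz,\qquad u,v\in N.
\]
Let $R\geq1$ be such that the projection of $\supp f$ to $Q$ lies in the ball of radius $R$. The integrand vanishes for $|z|>R$, so $F$ is bounded and continuous.

\begin{theorem}\label{ThmCLLT}
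Assume \ref{A1}, \ref{A2} and \ref{A3}. Let $M\geq M_0$ and $f\in C_c(G)$. For $\delta\in(0,1/4)$, put $k=\lfloor(1-\delta)n/2\rfloor$ and $A=\{H_k<M,\ H_k^*<M\}$. Then
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\Big|n^\kappa\,\EE(f(Z_n);A)-c_\mu\iint F\,d\nu_M\,d\nu_M^*\Big|=0.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{ThmCLLT}}
Let $m=n-2k$, so that $m/n\to\delta$, and note that $k\geq n/4$ for large $n$. Put $\widetilde Z_n=B_kY_n(B_k^*)^{-1}$. Then $\EE(f(Z_n);A)=I_1+I_2$, where
\[
I_1=\EE\big(f(\widetilde Z_n);A\big),\qquad I_2=\EE\big(f(Z_n)-f(\widetilde Z_n);A\big).
\]
Both $f(Z_n)$ and $f(\widetilde Z_n)$ vanish unless $|Y_n|\leq R$.

\textit{Limit of $I_1$.} We have $Y_n=Y_kY'(Y_k^*)^{-1}$, where $Y'$ has the law of $Y_m$ and is independent of the two outer blocks. Therefore
\begin{equation}\label{I1}
n^\kappa I_1=n^p\,\EE\big(\Psi_n(B_k,D_{1/\sqrt n}Y_k,B_k^*,D_{1/\sqrt n}Y_k^*);A\big),
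\end{equation}
where
\[
\Psi_n(u,y,v,y')=n^{d_Q/2}\,\EE f\big(u\,(D_{\sqrt n}y)\,Y_m\,(D_{\sqrt n}y')^{-1}v^{-1}\big).
\]
By \eqref{BBllt} and \eqref{graded},
\[
\Psi_n(u,y,v,y')\longrightarrow F(u,v)\,\rho_\delta(y^{-1}\circ y'),
\]
uniformly for bounded $y,y'$. The convergence is also uniform for bounded $u,v$. Indeed, the functions $z\mapsto f(uzv^{-1})$ then form a relatively compact family for the uniform norm, with a common compact support, so \eqref{BBllt} extends from a finite net to the whole family. The limit is bounded and continuous.

The two outer blocks are independent. By Theorem \ref{ThmCILT}, $n^p$ times the law on $A$ of the argument of $\Psi_n$ in \eqref{I1} converges weakly to a finite product measure. In particular these measures are tight. Lemma \ref{LemFree}, with the free block $(k,n-k]$, then shows that the complement of a large compact set contributes arbitrarily little to \eqref{I1}. With $t=(1-\delta)/2=\lim k/n$, and after rescaling $y$ and $y'$ by $D_{\sqrt t}$, we obtain
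\[
\lim_{n\to\infty}n^\kappa I_1=t^{-\kappa}\iint\omega(y)\,\rho_{\delta/t}(y^{-1}\circ y')\,\omega^*(y')\,dy\,dy'\ \iint F\,d\nu_M\,d\nu_M^*.
\]
As $\delta\to0$, the convolution of $\omega$ with $\rho_{\delta/t}$ on $(\fq,\circ)$ tends to $\omega$ in $L^1$. Since $\omega^*$ is bounded,
\begin{equation}\label{I1lim}
\lim_{\delta\to0}\lim_{n\to\infty}n^\kappa I_1=c_\mu\iint F\,d\nu_M\,d\nu_M^*.
\end{equation}

\textit{Bound of $I_2$.} Let $A'=A\cap\{|Y_n|\leq R\}$. For $\eta>0$ consider the events
\begin{gather*}
\Gamma_1=\{h(S_k)\geq-2\eta\sqrt n\}\cup\{|B_k|_N\geq\eta^{-1}\},\\
\Gamma_2=\Big\{\max_{k\leq j\leq n-k}h(S_j-S_k)>\eta\sqrt n\Big\},\qquad
\Gamma_3=\Big\{\max_{j\leq n}|X_j|>n^{1/4}\Big\}.
\end{gather*}
Apply Lemma \ref{LemFree} with the free block $(k,n-\lfloor n/4\rfloor]$, and use \eqref{cone1} for the last $\lfloor n/4\rfloor$ steps. For every $\Gamma\in\sF_k$ this gives
\[
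\PP(A'\cap\Gamma)\leq c_Mn^{-d_Q/2-p/2}\,\PP(\Gamma,\,H_k<M)+o(n^{-\kappa}),
\]
with $c_M$ independent of $\delta$. In particular $\PP(A')=O(n^{-\kappa})$. Moreover, by Theorems \ref{ThmDW} and \ref{ThmCILT},
\begin{equation}\label{G1}
\limsup_{n\to\infty}n^\kappa\,\PP(A'\cap\Gamma_1)\leq c_M\big(\omega_0\{h\geq-4\eta\}+\nu_M\{|\cdot|_N\geq\eta^{-1}\}\big).
\end{equation}
The right hand side tends to $0$ with $\eta$.

Next cut the middle block into two halves. On $\Gamma_2$, the partial sums of the $\pi(X_j)$ over one of the halves exceed $c\eta\sqrt n$ in norm. By Doob's inequality and Lemma \ref{LemMom}, this has probability at most $c_\eta(m/n)^{1+d_Q/2}$, and it is independent of $A$. Taking the other half as a free block, we get
\begin{equation}\label{G2}
\limsup_{n\to\infty}n^\kappa\,\PP(A'\cap\Gamma_2)\leq c_{M,\eta}\,\delta.
\end{equation}
By \ref{A2}, $\PP(\Gamma_3)=o(n^{-\kappa})$.

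Outside $\Gamma_1\cup\Gamma_2\cup\Gamma_3$ we have $h(S_j)\leq-\eta\sqrt n$ and $|Y_j|\leq n^{5/4}$ for $k\leq j\leq n-k$. By \eqref{BY} and Lemma \ref{LemContr},
\[
|B_k^{-1}B_{n-k}|_N\leq cn^c\exp\big(-\eta\sqrt n+cn^{1/4}\big).
\]
As $|B_k|_N<\eta^{-1}$, the element $B_{n-k}B_k^{-1}$ tends to $1$ uniformly on this event. By \eqref{dual}, $Z_n=B_{n-k}B_k^{-1}\widetilde Z_n$. Since $f$ is uniformly continuous, this event contributes $o(1)\,\PP(A')=o(n^{-\kappa})$ to $I_2$. Letting $\delta\to0$ and then $\eta\to0$ in \eqref{G1} and \eqref{G2}, we conclude that
\[
\lim_{\delta\to0}\limsup_{n\to\infty}n^\kappa|I_2|=0.
\]
Together with \eqref{I1lim}, this proves the theorem.\qed

\subsection{Proof of Theorems \ref{ThmMain} and \ref{ThmDrift} and of Corollary \ref{CorHeat}}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We may assume that $f\geq0$. Since $k\leq\lfloor n/2\rfloor$, Theorem \ref{ThmCLLT} and \eqref{loc1} give
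\[
\limsup_{n\to\infty}\Big|n^\kappa\,\EE f(Z_n)-c_\mu\iint F\,d\nu_M\,d\nu_M^*\Big|\leq c/M,\qquad M\geq M_0.
\]
So the integrals stay bounded as $M\to\infty$, and they increase to $\iint F\,d\nu\,d\nu^*$. This proves \eqref{main} and shows that $\mu_\infty$ is a Radon measure. It is non-zero because $\nu$ and $\nu^*$ are.

If $g=bq$, then $guzv^{-1}=(g\cdot u)(qz)v^{-1}$. The stationarity of $\nu$ and the left invariance of $dz$ thus give $\mu*\mu_\infty=\mu_\infty$. Likewise $uzv^{-1}g=u(zq)(g^{-1}\cdot v)^{-1}$, so the stationarity of $\nu^*$ and the right invariance of $dz$ give $\mu_\infty*\mu=\mu_\infty$. Finally, the non-empty closed set $\supp\mu_\infty$ is stable under multiplication by $\supp\mu$, which implies the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDrift}]
The law $\mu_\vartheta$ satisfies \ref{A1} and \ref{A2}. As $e^{\vartheta\circ\pi}$ is a character of $G$, we have $\mu^{*n}(f)=\varrho^n\mu_\vartheta^{*n}(fe^{-\vartheta\circ\pi})$. Apply Theorem \ref{ThmMain} to $\mu_\vartheta$.
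\end{proof}

\begin{proof}[Proof of Corollary \ref{CorHeat}]
For part 1, write $\varphi_n(g)=\EE\varphi_1(Z_{n-1}^{-1}g)$. For $g$ in a compact set, the functions $x\mapsto\varphi_1(x^{-1}g)$ form a compact family with a common compact support. Hence $n^\kappa\varphi_n(g)$ converges locally uniformly to $\int\varphi_1(x^{-1}g)\,\mu_\infty(dx)$, which is a density of $\mu_\infty*\mu=\mu_\infty$. If $\mu$ is symmetric, then $\mu_\infty$ has full support and this integral is positive.

For part 2, let $\mu_t$ be the law with density $\varphi_t$. The heat kernel is smooth and positive and has moments of all orders (see \cite{VSC}). The image of $\mu_t$ under $\pi$ is a centred Gaussian law with covariance proportional to $t$. So each $\mu_t$ satisfies \ref{A1} and \ref{A2}, with the same $\kappa$. By Theorem \ref{ThmMain}, for $f\in C_c(G)$ the continuous function $t\mapsto t^\kappa\mu_t(f)$ has a finite limit along $(ns)_{n\geq1}$ for every $s>0$. A continuous function with this property has a limit at infinity, by the Croft--Kingman lemma \cite{Kin}. Thus $t^\kappa\mu_t$ converges vaguely to the limit measure $\mu_\infty$ of $\mu_1$.

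It follows that, as $t\to\infty$, the non-negative functions $(s,g)\mapsto t^\kappa\varphi_{t+s}(g)$ on $(-1,1)\times G$ are bounded in $L^1_{\rm loc}$ and converge to $ds\,\mu_\infty(dg)$ as distributions. They all solve the same heat equation, which is hypoelliptic \cite{Hor}. By the closed graph theorem they are bounded in $C^1_{\rm loc}$, so they converge locally uniformly. The limit is a continuous density of $\mu_\infty=\mu_\infty*\mu_1$. By Fatou's lemma it is everywhere at least $\int\varphi_1(x^{-1}g)\,\mu_\infty(dx)>0$.
\end{proof}

\section{Appendix: Proof of the conditioned integral limit theorem}\label{SecApp}

\subsection{Auxiliary results}
The bound \eqref{cone1} is known. It is recorded, for instance, by Pham, Peign\'e and Son \cite{PPS}, who prove local limit theorems for non-lattice walks in cones of $\RR^d$. We include a short argument.

\begin{proof}[Proof of Lemma \ref{LemCone}]
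By monotonicity it suffices to prove \eqref{cone1} for large $M$. Put $j=\lceil M^2\rceil$. The subadditivity of $h$ gives
\[
\PP(H_{j+n}<M_0)\geq\PP\big(H_j<M_0,\ h(S_j)\leq-\sqrt j\,\big)\,\PP(H_n<M).
\]
By Theorem \ref{ThmDW}, the left hand side is at most $cn^{-p/2}$ and the first factor on the right is at least $cj^{-p/2}$. This proves \eqref{cone1}.

Let $a_n=\EE(|Y_n|^r;H_n<M)^{1/r}$. For $n\geq2$ and $k=\lfloor n/2\rfloor$ we have $|Y_n|\leq|Y_k|+|Y_k^{-1}Y_n|$, and the last term is independent of $\sF_k$. By Minkowski's inequality, \eqref{cone1} and Lemma \ref{LemMom},
\[
a_n\leq a_k+c_rM^{p/r}n^{(r-p)/(2r)}.
\]
Since $r>p$ and $a_1\leq c_r$, iteration gives \eqref{cone2}.

For $t>n/2$, the bound \eqref{cone3} follows from \eqref{cone1} and the inequality
\[
\PP(\Gamma,\,H_n<M)\leq\PP(H_t<M)^{1/2}\,\PP(\Gamma,\,H_t<M)^{1/2}.
\]
Let $t\leq n/2$. On $\{H_n<M\}$ we have $h(S_j-S_t)<M+c|Y_t|$ for $t\leq j\leq n$. By the Markov property and \eqref{cone1},
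\[
\PP(\Gamma,\,H_n<M)\leq cn^{-p/2}\,\EE\big((M+|Y_t|)^p;\Gamma,\,H_t<M\big).
\]
By \eqref{cone1} and \eqref{cone2}, $\EE((M+|Y_t|)^{2p};H_t<M)\leq cM^{3p}t^{p/2}$. The Cauchy--Schwarz inequality now gives \eqref{cone3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemRep}]
We use Nagaev's theorem \cite{Nag}. For a centred real random walk $(\xi_j)$ with $\xi_0=0$, variance $\sigma^2>0$ and finite third moment,
\[
\sup_{x\geq0}\Big|\PP\Big(\max_{j\leq t}\xi_j\leq x\Big)-2\Phi\Big(\frac{x}{\sigma\sqrt t}\Big)+1\Big|\leq\frac{c}{\sqrt t},
\]
where $\Phi$ is the standard normal distribution function. Hence this maximum falls in a given interval of length $L\geq1$ with probability at most $cL/\sqrt t$.

For $t\geq2$ define
\[
\Gamma_t=\Big\{\max_{\lfloor t/2\rfloor\leq j\leq t}h(S_j)>-t^{1/4}\Big\}\cup\Big\{\max_{j\leq t}|X_j|>t^{1/8}\Big\}.
\]
Suppose that the first of these two events occurs together with $H_t<M$. Then, for some $\alpha\in\sR_0$, the maximum of $\re\alpha(S_j)/|\re\alpha(s_0)|$ over $\lfloor t/2\rfloor\leq j\leq t$ lies in $(-t^{1/4},M)$. Given $\sF_{\lfloor t/2\rfloor}$, this has probability at most $cMt^{-1/4}$. Using \eqref{cone1} at time $\lfloor t/2\rfloor$, and \ref{A2} for the second event, we get
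\[
t^{p/2}\,\PP(\Gamma_t,\,H_t<M)\leq cM^{p+1}t^{-1/4}.
\]
Let $\Lambda_{\ell,n}$ be the union of the $\Gamma_t$ over those $t=\lfloor n2^{-i}\rfloor$, $i\geq0$, which are at least $\ell$. The required bound on its probability follows from \eqref{cone3} by summing a geometric series.

The corresponding intervals $(\lfloor t/2\rfloor,t]$ cover $[\ell,n]$, so $h(S_j)<0$ on $[\ell,n]$ outside $\Lambda_{\ell,n}$. Outside $\Gamma_t$, for $\lfloor t/2\rfloor<j\leq t$, Lemma \ref{LemContr} gives
\[
|Y_{j-1}b_jY_{j-1}^{-1}|_N\leq ct^c\exp\big(-t^{1/4}+ct^{1/8}\big)\leq ct^{-2}.
\]
Summing over $j$ and $t$ yields $|B_\ell^{-1}B_n|_N\leq c/\ell$. In the same way $|Y_nuY_n^{-1}|_N\leq c_u/n$ outside $\Gamma_n$. Since $Z_n\cdot u=B_nY_nuY_n^{-1}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmCILT}}
For $s\in\sC$, let $T_s$ be the exit time of $s+\pi(W_t)$ from $\sC$. If $m/n\to t>0$ and $s_n\to s\in\sC$, then
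\begin{equation}\label{joint}
\big(D_{1/\sqrt n}Y_m,\ \mathbf 1\{\tau_{\sqrt ns_n}>m\}\big)\longrightarrow\big(W_t,\ \mathbf 1\{T_s>t\}\big)\quad\text{in law}.
\end{equation}
Indeed, by Theorem \ref{ThmBB}, the independence of increments and \eqref{graded}, the finite-dimensional distributions of $(D_{1/\sqrt n}Y_{\lfloor nv\rfloor})_{v\geq0}$ converge to those of $W$. The projections of these processes to $\RR^d$ are tight by Donsker's theorem. Finally, $\max_{v\leq t}h(s+\pi(W_v))$ is the largest of finitely many maxima of one-dimensional Brownian motions, so it has no atom.

\textit{Convergence of the $Q$-component.} Fix $x\in\sC$ with $V(x)>0$, and let $\PP_n=\PP(\,\cdot\mid\tau_x>n)$, with expectation $\EE_n$. We have $\{\tau_x>n\}\subset\{H_n<M\}$ for some $M$ depending on $x$. By \eqref{cone2}, the variables $D_{1/\sqrt n}Y_n$ are tight under $\PP_n$. Let $\ee\in(0,1)$ and $k=\lfloor\ee n\rfloor$. By \eqref{cone3} and \eqref{cone2} with $r=2p$,
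\[
\PP_n(|Y_k|>\eta\sqrt n)\leq c_x(\ee/\eta^2)^{p/2},\qquad\eta>0.
\]
In view of \eqref{graded}, it follows that for $F\in C_c(\fq)$,
\[
\lim_{\ee\to0}\limsup_{n\to\infty}\big|\EE_nF(D_{1/\sqrt n}Y_n)-\EE_nF\big(D_{1/\sqrt n}(Y_k^{-1}Y_n)\big)\big|=0.
\]
On the other hand, the Markov property at time $k$, Theorem \ref{ThmDW} and \eqref{joint} give
\[
\lim_{n\to\infty}\EE_nF\big(D_{1/\sqrt n}(Y_k^{-1}Y_n)\big)=\ee^{-p/2}\int_\sC\EE\big(F(W_{1-\ee});T_{\sqrt\ee s}>1-\ee\big)\,\omega_0(ds).
\]
The right hand side does not depend on $x$. Therefore $\EE_nF(D_{1/\sqrt n}Y_n)$ converges to a limit independent of $x$. By tightness, these limits define a probability $\Omega$ on $\fq$. Its image under $\pi$ is $\omega_0$, so $\Omega(\sD)=1$.

\textit{Density of $\Omega$.} The Markov property at time $\lfloor n/2\rfloor$, together with \eqref{joint} and \eqref{graded}, shows that
\begin{equation}\label{entrance}
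\Omega(F)=2^{p/2}\int_\sD\EE\big(F(y\circ W_{1/2});T_{\pi(y)}>1/2\big)\,\Omega'(dy),
\end{equation}
where $\Omega'$ is the image of $\Omega$ under $D_{1/\sqrt2}$. So $\Omega$ has a density $\omega\leq2^{p/2}\sup\rho_{1/2}$.

Fix $y\in\sD$, and let $\psi(t,\cdot)$ be the density of $y\circ W_t$ on the event $\{T_{\pi(y)}>t\}$. In the sense of distributions on $(0,\infty)\times\sD$,
\[
\partial_t\psi=\frac12\sum_{i=1}^dU_i^2\psi-U_0\psi .
\]
The fields $U_1,\dots,U_d$ generate the Lie algebra of $(\fq,\circ)$, so $\psi$ has a smooth version by H\"ormander's theorem \cite{Hor}. By Bony's maximum principle \cite{Bon}, the zero set of a non-negative solution is invariant under the flows of $U_1,\dots,U_d$ within the domain. By Chow's theorem, these flows join any two points of the connected open set $\sD$. Thus $\psi(1/2,\cdot)$ is either positive on $\sD$ or identically zero. The second case is impossible, because $\PP(T_{\pi(y)}>1/2)>0$. By \eqref{entrance}, $\omega>0$ almost everywhere on $\sD$.

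\textit{Joint convergence.} Fix $M\geq M_0$. Let $\varphi$ be a bounded Lipschitz function on $N$, let $F$ be bounded and continuous on $\fq$, and let $\ell\geq2$. We condition on $\sF_\ell$ and apply the first step with $x=Ms_0+S_\ell$. The factor $Y_\ell$ disappears under the rescaling, and points with $V(x)=0$ contribute nothing. By \eqref{cone1}, the conditional expectations multiplied by $n^{p/2}$ are dominated by $c(M+|Y_\ell|)^p$ for $n\geq2\ell$. Hence
\begin{multline*}
\lim_{n\to\infty}n^{p/2}\,\EE\big(\varphi(B_\ell)F(D_{1/\sqrt n}Y_n);H_n<M\big)\\
=\EE\big(\varphi(B_\ell)V(Ms_0+S_\ell);H_\ell<M\big)\,\Omega(F).
\end{multline*}
By Lemma \ref{LemRep}, replacing $B_\ell$ by $Z_n\cdot u$ on the left hand side causes an error $O(\ell^{-1/8})$, uniformly in $n\geq\ell$. It follows that the limit
\[
\nu_M(\varphi):=\lim_{\ell\to\infty}\EE\big(\varphi(B_\ell)V(Ms_0+S_\ell);H_\ell<M\big)
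\]
exists, and that the assertion of the theorem holds for $\Psi(b,y)=\varphi(b)F(y)$.

By \eqref{cone3}, for fixed $\ell$ the laws of $B_\ell$ given $H_n<M$ are tight. By Lemma \ref{LemRep}, so are the laws of $Z_n\cdot u$ given $H_n<M$. Therefore $\nu_M$ is a measure, of total mass $V(Ms_0)>0$, and the convergence extends to all bounded continuous $\Psi$. The measures $\nu_M$ increase with $M$ because the events $\{H_n<M\}$ do.\qed

\end{document}
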